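\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\cG}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arccot}{arccot}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{mainthm}[lemma]{Main Uniformization Theorem}
\newtheorem{realthm}[lemma]{Realization Theorem}
\newtheorem{typethm}[lemma]{Type Theorem}
\newtheorem{arealemma}[lemma]{Area Lemma}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title{Uniformization of disk configurations with arbitrary overlaps, via dual metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A covering of a surface by round disks determines a convex hyperbolic polyhedron, and hence a spherical cone metric which records the overlap angles. We determine which complete metrics arise in this way, on every surface covered by the plane. We also show that the metric determines both the disks and the flat or hyperbolic surface on which they lie. This extends the Rivin--Hodgson theorem to polyhedra with infinitely many faces, and the He--Schramm uniformization theorem to overlapping disks, with no bound on angles, degrees or multiplicities. An existence theorem for prescribed overlap angles in $[0,\pi)$ follows.

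We also give a criterion on the contact graph alone which decides whether a configuration fills the Euclidean or the hyperbolic plane. This proves a conjecture of Mishchenko for connected configurations whose holes have boundedly many sides. Without a condition on the holes the conjecture is false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{circle packing} is a family of closed round disks with disjoint interiors. The \emph{contact graph} of any family of disks has the disks as vertices, two being adjacent when they meet. He and Schramm \cite{HS93} proved that every triangulation of the plane is the contact graph of a locally finite circle packing in exactly one of $\C$ and the unit disk $\D$, and that this packing is essentially unique.

Mishchenko \cite{M} extended the uniqueness to overlapping disks of which no three share a point. He noted in \cite[\S2.2]{M} that there was no matching existence theorem, and that even its correct statement was unclear. He also conjectured that the contact graph alone distinguishes $\C$ from $\D$. We address both questions.

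For finitely many disks the right data were found by Rivin and Hodgson. We now describe these data for infinite families. A \emph{disk cover} of a domain $U\subset\hat\C$ is a family of closed disks which is locally finite in $U$ and has union $U$. A configuration with triangular interstices becomes a disk cover when we add, for each interstice, the disk orthogonal to its sides. Removing from $\HH^3$ the open half-spaces over the disks leaves a convex polyhedron $P$. We always discard the disks which carry no face of $P$. A disk cover of a complete flat or hyperbolic surface $U/\Gamma$, where $U=\C$ or $\D$, is a $\Gamma$-invariant disk cover of $U$.

\begin{definition}
The \emph{dual} of $P$ is the following spherical complex $P^*$.
\begin{itemize}
\item It has a vertex for each face of $P$.
\item For each edge of $P$ it has an edge of length $\pi-\Theta$. Here $\Theta$ is the dihedral angle, which is the overlap angle of the two disks.
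\item For each finite vertex of $P$ it has the spherical polygon of outward unit normals there, and for each ideal vertex it has a round hemisphere.
\end{itemize}
The \emph{dual} of a disk cover of $U/\Gamma$ is $P^*/\Gamma$.
\end{definition}

\begin{definition}
A \emph{spherical cone surface} is a connected surface with a length metric of curvature $1$ away from a discrete set of cone points. It is \emph{admissible} if all cone angles exceed $2\pi$, its universal cover is CAT(1), and every closed geodesic of length $2\pi$ in the universal cover bounds a round hemisphere.
\end{definition}

Our main result is the following.

\begin{mainthm}\label{main}
Let $S$ be a complete spherical cone surface whose universal cover is homeomorphic to the plane. Then $S$ is the dual of a disk cover of a complete flat or hyperbolic surface if and only if $S$ is admissible. That surface and its disk cover are unique, up to isometry in the hyperbolic case and up to similarity in the flat case.
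\end{mainthm}

Thus complete admissible planes classify the convex polyhedra with complete dual whose disks cover $\C$ or $\D$. Any number of disks may share a point, and $S$ may have infinite topological type.

When no vertex of the polyhedron is to lie in $\HH^3$, admissibility becomes a system of linear inequalities. Call a locally finite cellulation \emph{polyhedral} if its closed faces are disks, any two of which meet in at most one vertex or one edge.

\begin{realthm}\label{real}
Let $G=(V,E)$ be the $1$-skeleton of a polyhedral cellulation of the plane, let $\Theta:E\to[0,\pi)$, and give each edge $e$ the length $\pi-\Theta(e)$. Suppose that:
\begin{enumerate}
\item every simple cycle has length at least $2\pi$, with equality only if it bounds a face;
\item every simple edge path with both ends on a face, and not contained in that face, has length greater than $\pi$;
\item every infinite simple path has infinite length.
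\end{enumerate}
Then there are disks $\{D_v\}_{v\in V}$, locally finite in $\C$ or in $\D$, such that $D_u$ and $D_v$ overlap at angle $\Theta(uv)$ for every edge $uv$. The circles of a face of length $2\pi$ pass through a common point. The circles of every other face bound an interstice, and these interstices are the components of the uncovered set. Two disks are disjoint if their vertices share no face and are more than $\pi$ apart.
\end{realthm}

For a triangulation, (1) and (2) follow from the inequalities $\sum_{i=1}^n\Theta(e_i)<(n-2)\pi$ on simple cycles. This is the obstruction identified in \cite[\S2.2]{M}. Condition (3) holds, for example, if $\sup\Theta<\pi$. The case $\Theta=0$ is the existence theorem of He and Schramm.

Our last theorem decides between the two planes. A set of vertices is \emph{independent} if no two of them are adjacent.

\begin{typethm}\label{type}
Consider a locally finite family of closed disks in $U=\C$ or $\D$, with connected contact graph $G$. Suppose that for some $k$ every component of the uncovered set has compact closure in $U$ and touches at most $k$ disks. Fix a vertex $v_0$. Then $U=\C$ if and only if for every $\varepsilon>0$ there are vertex weights $\rho\ge0$ such that
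\begin{itemize}
\item $\sum\rho\ge1$ along every infinite simple path from $v_0$, and
\item $\sum\rho^2<\varepsilon$ on every independent set.
\end{itemize}
In particular $G$ determines $U$.
\end{typethm}

The last sentence is \cite[Conjecture 12.2]{M}, except that the conjecture only requires the uncovered components to be bounded. That is too weak. For each $j\ge2$, center a closed chain of $n_j$ equal tangent disks on $|z|=j$. For a second configuration, center a chain of $n_j$ disks on $|z|=1-1/j$. If $n_j$ grows fast, the two configurations have the same contact graph and bounded holes, yet one lies in $\C$ and the other in $\D$.

After reviewing earlier work in Section \ref{related}, we prove basic estimates in Section \ref{prelim}. Section \ref{areasec} contains the Area Lemma, which compares two configurations without any bound on their overlaps, and the proof of Theorem \ref{type}. Sections \ref{approx} and \ref{exist} prove existence when $S$ is a plane, and Section \ref{unique} proves uniqueness. Section \ref{finish} completes the proofs of Theorems \ref{main} and \ref{real}. Section \ref{open} describes what remains open.

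\section{Related work}\label{related}

\subsection{Hyperbolic polyhedra}
Rivin and Hodgson \cite{RH} characterized the duals of compact convex polyhedra. Rivin extended this to finite volume; see also \cite{CD} for the necessity.

\begin{theorem}[Rivin \cite{Ri}]\label{rivin}
A spherical cone metric on the $2$-sphere, with at least one cone point, is the dual of a convex polyhedron of finite volume if and only if the following hold: all cone angles exceed $2\pi$, all closed geodesics have length at least $2\pi$, and those of length $2\pi$ bound round hemispheres.
\end{theorem}

Conditions (1) and (2) of Theorem \ref{real} are those of Bao and Bonahon \cite{BB} for finite hyperideal polyhedra. For closed surfaces without hemispheres, Theorem \ref{main} is due to Schlenker \cite{S} and Fillastre \cite{F} in genus at least two, and to Fillastre and Izmestiev \cite{FI} for the torus.

\subsection{Infinite configurations}
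He \cite{He} proved existence and rigidity for overlap angles at most $\pi/2$. Ge, Jia, Yu and Zhou \cite{GJYZ} allow obtuse angles for a class of patterns which they call regular, and obtain infinite trivalent polyhedra. Infinite ideal polyhedra are constructed in \cite{GHYZ,GYZ}. These works prescribe the combinatorics of the polyhedron. Theorem \ref{main} treats all combinatorial types together, and its condition is necessary and sufficient among complete metrics. The companion problem, in which the induced metric on $\partial P$ is prescribed, is studied in \cite{LW,LLR,LLRZ}.

\subsection{Vertex extremal length}
He and Schramm \cite{HS95} determine the type of a circle packing by the criterion of Theorem \ref{type}, with $\sum\rho^2$ taken over all vertices. Ge, Yu and Zhou \cite{GYZ} found that vertex extremal length no longer detects the type of a pattern when arbitrary angles are allowed. Our criterion uses the full contact graph and sums only over independent sets.

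\subsection{Sources of the methods}
The length--area method is that of \cite{HS95}, with a covering argument in the spirit of \cite{HK}. Our compactness argument is a local version of the one in \cite{RH}. Monotonicity of angles in the radii goes back to Thurston; compare \cite{FI}. The use of a Schwarz lemma for both types follows \cite{He}, and the appeal to $K_{3,3}$ is familiar from proofs of Tutte's theorem \cite{T}.

We use three standard facts from metric geometry.
\begin{itemize}
\item A compact, locally CAT(1) length space which is not CAT(1) contains an isometrically embedded circle of length less than $2\pi$ \cite[II.4.16]{BH}.
\item Gluing CAT(1) spaces along complete $\pi$-convex subsets gives a CAT(1) space \cite[II.11.1]{BH}.
\item In a CAT(1) space, a loop of length less than $2\pi$ is filled by a $1$-Lipschitz image of a convex spherical disk of area less than $2\pi$ \cite{Re}.
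\end{itemize}

\section{Preliminaries on dual metrics}\label{prelim}

Throughout, $C$ denotes an absolute constant which may change from line to line. A \emph{polyhedron} is a locally finite intersection $P$ of half-spaces in $\HH^3$, with nonempty interior and connected boundary. We require its faces to have finitely many sides and finite area, and we require $P$ to be a vertical prism over a compact polygon near each ideal vertex placed at $\infty$. Convex polyhedra of finite volume qualify, and so do the polyhedra of disk covers of $\C$ or $\D$. By Gauss--Bonnet, the cone angle of $P^*$ at a vertex $v$ is $2\pi$ plus the area of the face $F_v$.

The \emph{cap} over a circle of length $\Lambda\ge2\pi$ is the spherical cone of angle $\Lambda$ and radius $\pi/2$. For $\Lambda=2\pi$ it is a hemisphere. We often use the following fact.
\begin{itemize}
\item[$(*)$] A geodesic which crosses the interior of a cap spends length exactly $\pi$ there. Its points of entry and exit are at least $\pi$ apart along the boundary.
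\end{itemize}
Edges of $S=P^*$ are shorter than $\pi$, so the round hemispheres in $S$ are exactly the cells of the ideal vertices. We call their boundaries \emph{equators}. Let $S^0$ be the complement of the open hemispheres. By $(*)$, a shortest path between points of $S^0$ can be chosen in $S^0$.

We work in the hyperboloid model in $\mathbb R^{3,1}$. A point $s\in S^0$ is the outward unit normal $x(s)$ of a support plane of $P$. This plane bounds the closed disk $B_s=\{\xi:\ip{\xi}{x(s)}\ge0\}$, where ideal points are represented by future null vectors. If $s$ lies in a cell, then $B_s$ lies in the union of the disks of its vertices. Give $\hat\C$ the visual metric from a point $p\in P$, and let $r(s)\le\pi/2$ be the radius of $B_s$.

\begin{lemma}\label{basic}
Let $P$ be a polyhedron whose dual $S$ is complete.
\begin{enumerate}
\item Let $X(t)$ be the restriction of $x$ to a unit speed geodesic of $S$ lying in $S^0$. Then $X''+X=\sum A_i\delta_{t_i}$, where each $A_i$ is future timelike or null. It is timelike where the geodesic crosses an edge.
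\item If $d(s,t)\le\pi$, then $\ip{x(s)}{x(t)}\le\cos d(s,t)$.
\item For each $\xi$, the set $\{s:\xi\in B_s\}$ is connected and has diameter at most $\pi$.
\item The union of the disks along a geodesic in $S^0$ of length at most $10$ has diameter at most $C$ times their largest radius.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Within a cell, $X''+X=0$. When the geodesic crosses the dual of an edge $[y_1,y_2]$ of $P$, the derivative $X'$ jumps by a positive multiple of $u_2-u_1$, where $u_i$ is the unit tangent of that edge at $y_i$. This is a positive multiple of the midpoint of the edge.

At a vertex $v$ the jump is $a+b$, where $a$ and $b$ are the outward normals of two support lines of $F_v$. The polygon turns by at least $\pi$ between them in each direction. If the lines crossed, Gauss--Bonnet would make the turning less than $\pi$ on the side facing the crossing. Hence $\ip ab\le-1$, and $a+b$ is timelike or null. It is future pointing because it pairs negatively with interior points of $F_v$.

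(2) Put $d=d(s,t)$. Solving the equation in (1) forward from $0$ and backward from $t_i$ gives
\begin{align*}
\ip{X(0)}{X(d)}&=\cos d+\sum_i\sin(d-t_i)\ip{X(0)}{A_i},\\
X(0)&=X(t_i)\cos t_i-X'(t_i^-)\sin t_i+\sum_{j<i}A_j\sin t_j .
\end{align*}
We have $\ip{X(t_i)}{A_i}=0$ and $\ip{A_j}{A_i}\le0$. Since the speed is $1$ on both sides of $t_i$, we also have $\ip{X'(t_i^-)}{A_i}=-\frac12\ip{A_i}{A_i}\ge0$. So $\ip{X(0)}{A_i}\le0$ for all $i$.

(3) If $\xi$ lies in the closure of $P$, the set is empty or an equator. Otherwise, for $y$ outside the closure of $P$, let $\nu(y)\in S^0$ be the normal pointing to $y$ from its nearest point of $P$.

Suppose that $\xi\in B_s$. Take the ray to $\xi$ from a point where the plane $s$ touches $P$, and let $z$ be its last point in $P$. The plane $s$ contains $z$. For $y$ on the ray beyond $z$, the plane $\nu(y)$ separates $y$ from $P$, so $\xi$ is interior to $B_{\nu(y)}$. For $y$ near $z$, both $\nu(y)$ and $s$ lie in the convex set of normals at $z$. Thus $s$ is joined to $\nu(\xi)$ by a path whose disks, except perhaps $B_s$, contain $\xi$ in their interiors. This proves connectedness.

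If also $\xi\in B_t$, concatenate the two paths. The intermediate disks overlap $B_s$, so by (2) no intermediate point is at distance exactly $\pi$ from $s$. Hence $d(s,t)\le\pi$.

(4) It suffices to treat a geodesic parametrized by $0\le t\le1$. The function $f=-\ip Xp=\cot r$ is nonnegative and satisfies $f''+f\ge0$. So $f/\cos t$ is a convex function of $\tan t$, and $r_1=\arccot(f/\cos t)$ has at most two intervals of monotonicity. Since $\tan r=\tan r_1/\cos t$, the total variation of $r$ is at most $C\max r$. The center $c$ of the disk satisfies $|dc|^2=\sin^2r\,dt^2+dr^2$, and the claim follows.
\end{proof}

By (3), disks more than $\pi$ apart are disjoint. The sphere has finite area, so $r(s)\to0$ as $s\to\infty$.

\section{Our main technical result, the Area Lemma}\label{areasec}

Let $Z$ be a set with a symmetric reflexive relation, and let $N(s)$ be the set of elements related to $s$. The \emph{energy} $E(\rho)$ of a function $\rho:Z\to[0,\infty)$ is the supremum of $\sum_J\rho^2$ over the sets $J$ containing no two distinct related elements. A \emph{test pair} $(u,\rho)$ assigns in addition a nonempty set $u(s)\subset\mathbb R$ to each $s$, so that
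\[
\diam u(N(s))\le\sup_{N(s)}\rho\qquad\text{for all }s.
\]

\begin{arealemma}\label{area}
Let $(u,\rho)$ and $(\varphi,\sigma)$ be test pairs of finite energy. Let $R(s)$ be the smallest closed coordinate rectangle containing $u(N(s))\times\varphi(N(s))$. Then $\bigcup_sR(s)$ has outer area at most $C\sqrt{E(\rho)E(\sigma)}$.
\end{arealemma}

\begin{proof}
The idea is to select a single covering for the maximum of the two weights. Fix $\lambda>0$, and put $m=\max(\rho,\lambda\sigma)$ and $M(s)=\sup_{N(s)}m$. Call $s$ a \emph{peak} if $M(s)\le4m(s)$. Let $J$ be a maximal set of pairwise unrelated peaks.

If $s$ is not a peak, move to some $s'\in N(s)$ with $m(s')\ge M(s)/2>2m(s)$, and repeat. Since $m$ is bounded, we reach a peak. That peak lies in $N(j)$ for some $j\in J$, so its weight is at most $4m(j)$. The weights more than double at each move, so the values of $M$ along the way sum to at most $Cm(j)$.

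Hence $u(N(s))$ lies within $Cm(j)$ of a fixed point of $u(j)$, and $\varphi(N(s))$ lies within $Cm(j)/\lambda$ of a fixed point of $\varphi(j)$. The area is therefore at most
\[
\frac C\lambda\sum_{j\in J}m(j)^2\le C\Big(\frac{E(\rho)}\lambda+\lambda E(\sigma)\Big).
\]
Now minimize over $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{type}]
Suppose that $U=\C$. Choose $n$ annuli $R_i\le|z|\le2R_i$ surrounding $D_{v_0}$, so that no disk meets two of them. Let $\psi$ be the radial function which rises linearly by $1$ across each annulus and is locally constant elsewhere. Put $\rho(v)=\diam\psi(D_v)/n$. Every infinite simple path from $v_0$ has weight at least $1$. Disjoint disks of radii $r_v$ which meet the $i$th annulus satisfy $\sum\min(1,r_v/R_i)^2\le C$. So $\sum\rho^2\le C/n$ on independent sets.

Now suppose that $U=\D$, and that $\rho$ is a weight as in the statement. We may take $k\ge2$. Relate two disks if they meet or touch a common hole. The union of the disks is connected, so each hole has connected boundary, and the disks touching it span a connected subgraph.

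Let $u(v)$ be the infimum of the weights of paths from $v_0$ to $v$, and let $\varphi(v)=\operatorname{Im}D_v$. Then $(u,Ck\rho)$ and $(\varphi,Ck\diam D_v)$ are test pairs, with energies at most $Ck^2\varepsilon$ and $Ck^2$. Also $u(v_0)\le\sqrt\varepsilon$, and K\"onig's lemma gives $u\ge1/2$ outside a finite set.

Follow a horizontal ray at height $h$ from $D_{v_0}$ toward $\partial\D$. The disks which it meets give a sequence tending to infinity whose consecutive terms are related. So the rectangles $R(v)$ cover $[\sqrt\varepsilon,1/2]\times\{h\}$. The Area Lemma gives
\[
(1/2-\sqrt\varepsilon)\diam D_{v_0}\le Ck^2\sqrt\varepsilon,
\]
which is false for small $\varepsilon$.
\end{proof}

From now on $Z=S^0$, and two points are related if their distance is at most $10$.

\begin{lemma}\label{annuli}
Consider a disk cover of $U$ whose polyhedron has complete dual $S$. Let $w\in\partial U$ and $k\ge1$. There are arbitrarily small disjoint annuli $R_i\le\dist(z,w)\le2R_i$, $1\le i\le k$, with the following property. If $\psi$ rises linearly by $1$ across each annulus and is locally constant elsewhere, then $\varphi(s)=\psi(B_s)$ belongs to a test pair of energy at most $Ck$.
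\end{lemma}

\begin{proof}
Let $\mathcal A_i=\{R_i/2\le\dist(z,w)\le3R_i\}$, and let $W(s)$ be the union of the disks over $N(s)$. Suppose that $W(s)$ meets $\mathcal A_i$ and comes within $R_i/4$ of $w$. By Lemma \ref{basic}(4), one of its disks has radius at least $R_i/C$. All such $s$ lie in a compact subset of $S^0$, so the sets $W(s)$ lie in a compact subset of $U$. We can therefore choose $R_1>R_2>\cdots$ successively so that no $W(s)$ meets two of the $\mathcal A_i$.

Put $\sigma(s)=C\min(1,r(s)/R_i)$ if $B_s$ meets $\mathcal A_i$, and $\sigma(s)=0$ if it meets none of these annuli. Unrelated points have disjoint disks, so $E(\sigma)\le Ck$.

If $\psi$ is not constant on $W(s)$, then some $B_t$ with $t\in N(s)$ meets an annulus $R_i\le\dist(z,w)\le2R_i$. Let $m$ be the largest radius of a disk over $N(s)$ which meets $\mathcal A_i$. Travel from $t$ through $s$ to any point of $N(s)$ along two geodesics. As long as the disks meet $\mathcal A_i$, they stay within $Cm$ of $B_t$, by Lemma \ref{basic}(4). If $m/R_i$ is small, they thus never leave $\mathcal A_i$, and $\diam W(s)\le Cm$. In every case $\diam\varphi(N(s))\le C\min(1,m/R_i)$.
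\end{proof}

\section{Finite approximations}\label{approx}

In this section and the next, $S$ is a complete admissible surface homeomorphic to the plane.

Let $\Delta\subset S$ be a closed polygonal disk, with its intrinsic metric. Divide its boundary at $v_1,\dots,v_m$, $m\ge3$, into geodesic edges $e_i=[v_i,v_{i+1}]$ of length at most $1$ with no interior cone points. Choose $0<\varepsilon<1$ so that each $v_j$ is more than $2\varepsilon$ from every $e_i$ not containing it.

Join each $v_i$ to a new point $o$ by a \emph{spoke} of length $\pi-\varepsilon$. The edge $e_i$ and its two spokes form a loop longer than $2\pi$, to which we attach a cap $K_i$. The result is a sphere $\hat\Delta$.

\begin{lemma}\label{cap}
The sphere $\hat\Delta$ is the dual of a polyhedron of finite volume. Its hemispheres are hemispheres of $S$ contained in $\Delta$. The disk of each $v_i$ meets the disk of $o$. Points of $\Delta$ which are more than $\pi$ apart in $S$ have disjoint disks.
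\end{lemma}

\begin{proof}
All cone angles exceed $2\pi$, since each cap contributes $\pi$ at each of its boundary points. We examine the closed geodesics of length at most $2\pi$.

First let $\gamma$ be a simple closed geodesic for the intrinsic metric of $\Delta$. The disk which it bounds has inner angles at least $\pi$, so it has area at least $2\pi$ by Gauss--Bonnet. On the other hand, a filling of a simple loop in the plane $S$ covers the enclosed disk. By \cite{Re}, a simple loop shorter than $2\pi$ therefore encloses area less than $2\pi$. So $\gamma$ has length at least $2\pi$, and $\Delta$ is CAT(1).

A closed geodesic of $\Delta$ of length $2\pi$ is then simple. It is also a geodesic of $S$: otherwise we could shorten it by cutting a corner on the outside, which enlarges the enclosed disk. Hence it bounds a hemisphere.

Now let $\gamma$ be a closed geodesic of $\hat\Delta$, of length at most $2\pi$, which is not contained in $\Delta$. By $(*)$ it crosses caps at most twice.
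\begin{itemize}
\item If it crosses no cap, it contains two spokes and a path in $\Delta$ between their ends. Then it is longer than $2\pi$.
\item Suppose that it crosses $K_i$ once, from $p$ to $q$. The rest of $\gamma$ cannot leave $p$ or $q$ along $\partial K_i$, since the angle would be less than $\pi$. So $p,q\in e_i\cup\{o\}$. By $(*)$, one of them is $o$ and the other lies in $e_i$. The rest of $\gamma$ then follows a spoke to some $v_j\notin e_i$ and continues to $e_i$. Its length exceeds $\pi$, which is too long.
\item If it crosses caps twice, the two caps are distinct, again because of the angle. The two junctions lie on a common spoke, contrary to $(*)$.
\end{itemize}
So Theorem \ref{rivin} applies, and the hemispheres are as claimed.

No edge of the dual cellulation crosses a spoke, for it would have to continue for length at least $\pi/2$ on each side. So each spoke is an edge or a diagonal of a polygonal cell. This gives $\ip{x(o)}{x(v_i)}=-\cos\varepsilon$, and the two disks meet. Finally, a geodesic of $\hat\Delta$ of length at most $\pi$ with both ends in $\Delta$ lies in $\Delta$. The last claim thus follows from Lemma \ref{basic}(3).
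\end{proof}

Exhaust $S$ by polygonal disks $\Delta_n$, and let $P_n$ be polyhedra with duals $\hat\Delta_n$. Each ball of $S$ is a ball of $\hat\Delta_n$ for large $n$. It contains finitely many cone points, by completeness, and a geodesic shorter than $\pi$ is determined by its ends. So along a subsequence the cellulations $P_n^*$ stabilize on every compact set, to a cellulation $\mathcal T$ of $S$. Each $2$-cell $\phi$ of $\mathcal T$ corresponds, for large $n$, to a vertex $y_n(\phi)$ of $P_n$.

Move $P_n$ by an isometry so that one finite vertex, or else three ideal vertices, stay fixed. Call these the \emph{base vertices}. Pass to a subsequence along which every $y_n(\phi)$ converges in $\HH^3\cup\hat\C$.

\begin{lemma}\label{neck}
Finite vertices converge to points of $\HH^3$, and distinct ideal vertices have distinct limits.
\end{lemma}

\begin{proof}
Suppose not. In the upper half-space, we may assume that a finite vertex, or a pair of ideal vertices, tends to $0$. Translate horizontally so that this vertex, or one of the pair, is on the vertical axis. Join these vertices to the base vertices by paths of adjacent cells. Let $Y$ be the finite set of cells within distance $30$ of those paths.

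Since $Y$ is finite, along a subsequence we can dilate so that every $y_n(\phi)$, $\phi\in Y$, tends to $0$ or to $\infty$. We can arrange that the offending vertices still tend to $0$, while the finite base vertex, or at least two ideal ones, tend to $\infty$. Let $\Pi$ be the plane over the unit circle. Then each side of $\Pi$ contains a finite vertex or two ideal vertices.

Some edge $e_0$ along our paths crosses $\Pi$. Starting from it, list the edges $e_0,e_1,\dots$ through consecutive vertices of the convex polygon $P_n\cap\Pi$. Their duals form an edge path in $\mathcal T$. As long as this path has length at most $6\pi$, all cells around it belong to $Y$. So the edges $e_j$ converge to the vertical axis, and the exterior angles of $P_n\cap\Pi$ converge to the lengths of the dual edges.

The exterior angles of a convex polygon which shrinks to a point have sum tending to $2\pi$. Apply this to the convex hull of the listed vertices. It shows that the path closes up before its length reaches $5\pi$, and then that its length is exactly $2\pi$.

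Consider the angle of this loop at one of its vertices, on either side. It is the sum of the exterior angles of a face at its vertices on one side of $\Pi$. That part of the face has two further angles, both tending to $\pi/2$. By Gauss--Bonnet the sum is at least $\pi$.

So the loop is a closed geodesic of length $2\pi$, and it bounds a hemisphere. This means that the $e_j$ are all the edges at one ideal vertex. The vertices of a convex polyhedron on one side of a plane span a connected graph, so this ideal vertex is alone on its side of $\Pi$. That is a contradiction.
\end{proof}

\begin{lemma}\label{limit}
The disks of $P_n$ at the cone points of $S$ converge to a disk cover of a domain $U$. Its dual is $S$, and $\partial U$ is nonempty and connected.
\end{lemma}

\begin{proof}
The face of $P_n$ at a cone point $v$ has fixed positive area. By Lemma \ref{neck} it converges to a polygon $F_v$ of the same area. So the maps $x_n$ converge on $S^0$ to a map $x$ which is isometric on each cell. Lemma \ref{basic} gives
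\[
\ip{x(s)}{x(t)}\le\cos\min(d(s,t),\pi)
\]
in the limit, and disks more than $\pi$ apart have disjoint interiors. Hence $x$ is injective and proper.

Let $P$ be the intersection of the limit half-spaces, which form a locally finite family. It meets the plane of $v$ exactly in $F_v$, because $F_v$ is already cut out by the neighbors of $v$. The faces close up around each ideal vertex, and adjacent faces are not coplanar. So $P$ is a polyhedron.

The map $x$ sends cells isometrically into cells of $P^*$, and equators onto equators. Extending it over the hemispheres gives an injective proper map $S\to P^*$ of connected surfaces. By invariance of domain it is a homeomorphism, and hence an isometry.

Let $U=\bigcup_vB_v$. A point of $\partial B_v$ is interior to a neighboring disk or is an ideal vertex. In both cases finitely many disks cover a neighborhood of it. Each disk meets finitely many others, by Lemma \ref{basic}(3). So the disks form a disk cover of the domain $U$, and $\partial U$ is the set of their accumulation points. As $\mathcal T$ has one end, this set is a decreasing intersection of continua.
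\end{proof}

\section{Proof of existence}\label{exist}

It remains to show that the limit domain is round. The difficulty is that, near $\partial\Delta_n$, the polyhedra $P_n$ and $P$ may have unrelated combinatorics and arbitrarily many overlapping disks. The Area Lemma is insensitive to both.

\begin{proposition}\label{round}
The domain $U$ is a round disk or the complement of a point.
\end{proposition}

\begin{proof}
If $\partial U$ is a point we are done, so suppose that it is a nondegenerate continuum. Use the visual metric from a point lying in $P$ and in $P_n$ for all large $n$. Let $O_n$ be the disk of $o$ for $P_n$. Along a subsequence, $O_n$ converges to a closed disk or a point $O$. The interior of $O$ misses $U$, by Lemma \ref{basic}(3). It suffices to prove that $\partial U\subset O$, for then $O$ is a disk and $U=\hat\C\setminus O$.

We define a test pair $(u_n,\rho_n)$ on $S^0$. Write $B_s^n$ for the disks of $P_n$ and $r_n(s)$ for their radii. Outside $\Delta_n$ put $u_n=\{0\}$ and $\rho_n=0$. On $\Delta_n$ put
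\[
u_n(s)=\{\dist(z,O_n):z\in B_s^n\}.
\]
For $s$ interior to $\Delta_n$ put $\rho_n(s)=Cr_n(s)$. For $s\in\partial\Delta_n$, let $\rho_n(s)$ be $C$ times the maximum of $r_n$ on a boundary edge containing $s$.

To check the definition of a test pair, take a geodesic in $S^0$ of length at most $10$. If it lies in $\Delta_n$, apply Lemma \ref{basic}(4) to $P_n$. Otherwise each of its pieces in $\Delta_n$ ends on a boundary edge, and this edge leads to a vertex whose disk meets $O_n$. The same lemma then bounds all values of $u_n$ on the geodesic. Moreover $E(\rho_n)\le C$, since by Lemma \ref{cap} unrelated points take their weights from disjoint disks.

Suppose that $w\in\partial U$ and $\dist(w,O)=3\delta>0$. Given $k$, take the annuli and the test pair $(\varphi,\sigma)$ of Lemma \ref{annuli}, with $\psi$ ranging over $[0,k]$. Choose the annuli within $\delta$ of $w$, and so small that each of their circles meets both $U$ and $\partial U$.

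Choose a compact path in $U$ meeting all these circles. Its points within $\delta$ of $w$ are covered by finitely many disks $B_v$, each containing such a point. Fix $n$ so large that $u_n(v)$ contains a value greater than $\delta$ for each of them.

Let $0<h<k$, and take a circle about $w$ in one of the annuli on which $\psi=h$. Follow it from the path until it first reaches $\partial U$. Near its end, this arc is covered by disks $B_v$ with $v\notin\Delta_n$. So there is a chain of disks meeting the arc, consecutive ones intersecting, along which $u_n$ passes from above $\delta$ to $0$. Consecutive members of the chain are related, by Lemma \ref{basic}(3).

The rectangles of the Area Lemma therefore cover $[0,\delta]\times(0,k)$. This gives $\delta k\le C\sqrt k$, which is false for large $k$.
\end{proof}

\section{Proof of uniqueness}\label{unique}

Consider two disk covers, each of $\C$ or of $\D$, whose duals are identified with the same complete surface $S$. We mark the second cover by tildes. After a reflection, the two induce the same orientation on $S$. They have the same hemispheres, and hence the same $S^0$.

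Let $\cG$ be the union of the two $1$-skeleta. Its vertices are the cone points and the crossings of edges. Its faces are hemispheres or convex polygons of diameter less than $\pi$. Faces are $\pi$-convex, and hemispheres are cells of $P^*$. So any two faces meet in at most one vertex or one edge, and $\cG$ is $3$-connected.

For future null vectors $\xi$ and $\tilde\xi$, put $f=-\ip x\xi$ and $\tilde f=-\ip{\tilde x}{\tilde\xi}$. Both functions are sinusoidal along the edges of $\cG$, and $f(s)\le0$ exactly when $\xi\in B_s$. In this section $r$ and $c$ denote the Euclidean radius and center in a chart with $\xi$ at infinity. The scale of $\xi$ fixes that of the chart, so that where $f>0$ we have
\begin{equation}\label{flat}
f=1/r,\qquad |dc|^2=r^2ds^2+dr^2 .
\end{equation}

\begin{lemma}\label{signs}
Suppose that $f(q)=\tilde f(q)>0$ at a vertex $q$ of $\cG$. Then $f-\tilde f$ either vanishes at all neighbors of $q$, or takes both signs on them.
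\end{lemma}

\begin{proof}
On an edge from $q$ the difference is a multiple of $\sin t$, so it has the sign of its initial derivative.

Suppose that $q$ is a crossing. By Lemma \ref{basic}(1), along one of the two crossing edges $f$ is smooth while $\tilde f$ has a strictly convex corner. Along the other the roles are reversed. So both signs occur.

Suppose that $q$ is a cone point. Let $h(\theta)$ be the derivative of $\log f$ in the direction $\theta$ of $S^0$. The face $F_q$ projects vertically to a convex Euclidean polygon in $B_q$. The direction $\theta$ gives a support line of this polygon, namely the common chord of $B_q$ and the nearby disks in that direction. Its outward normal is the direction of $dc$, and it cuts off an arc of half-angle $\arccot h$.

By \eqref{flat}, as $\theta$ varies the normal turns by the length of the spherical curve with longitude $\theta$ and latitude $\arctan h(\theta)$. At an ideal vertex two chords share an end, so the normal turns by $\arccot h_1+\arccot h_2$. This is the length of a path through the north pole along two meridians. Altogether we get a spherical polygon of length $2\pi$, whose vertices lie on the meridians given by the edges of $\cG$ at $q$. The same holds for $\tilde h$.

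Now form the polygon of $h_t=(1-t)h+t\tilde h$ for $0<t<1$. At a vertex, let $\alpha_\pm$ be the angles which the two sides make with the northward meridian. Then $\alpha_-+\alpha_+<\pi$. Indeed, either one side follows that meridian, or the $\theta$-derivative of $h_t$ has a positive jump, by Lemma \ref{basic}(1).

The derivative of the length with respect to the latitude of this vertex is thus $-\cos\alpha_--\cos\alpha_+<0$. The lengths at $t=0$ and $t=1$ are equal. So $\tilde h-h$ vanishes at all the vertices or takes both signs.
\end{proof}

For a closed disk $B$ in an open round disk $D$, let $\tau_D(B)=\tanh(R/2)$, where $R$ is the hyperbolic radius of $B$ in $D$.

\begin{lemma}[Schwarz lemma]\label{schwarz}
Let $D$ and $\tilde D$ be open round disks, and let $W$ be the set of points $s$ on the edges of $\cG$ with $B_s\subset D$. Suppose that $W$ has compact closure, and that $\tilde B_s\subset\tilde D$ on this closure. Then $\tau_{\tilde D}(\tilde B_s)\le\tau_D(B_s)$ on $W$.
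\end{lemma}

\begin{proof}
At the boundary of $W$ we have $\tau\to1$. So if the claim fails, then $\tilde\tau/\tau$ has a maximum $M>1$ at some $q\in W$. Normalize so that $D=\tilde D=\D$, with $B_q$ and $\tilde B_q$ centered at $0$. The identity $\tau+1/\tau=(1+r^2-|c|^2)/r$ gives, near $q$,
\begin{equation}\label{expand}
\tau=r\Big(1+\frac{|c|^2}{1-r^2}+O(|c|^4)\Big).
\end{equation}
Hence $f-M\tilde f$ vanishes at $q$ and has nonpositive derivative along every edge direction. By Lemma \ref{signs}, or trivially if $q$ is interior to an edge, it vanishes along an edge. There $\tilde r=Mr$, and $|\tilde c|/|c|\to M$ at $q$ by \eqref{flat}. Now \eqref{expand} gives $\tilde\tau/\tau>M$ at nearby points of that edge, a contradiction.
\end{proof}

\begin{proposition}\label{uniq}
The two covers have the same domain, and they differ by an isometry of $\D$ or a similarity of $\C$.
\end{proposition}

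\begin{proof}
If $U=\C$ and $\tilde U=\D$, Lemma \ref{schwarz} with larger and larger $D$ gives $\tilde\tau=0$. This is absurd, so $U=\tilde U$. We next show that corresponding radii agree.

\emph{Case 1: $U=\D$.} Apply Lemma \ref{schwarz} with $D=(1-\varepsilon)\D$ and $\tilde D=\D$, and let $\varepsilon\to0$. By symmetry, $\tau=\tilde\tau$ on $\cG$.

\emph{Case 2: $U=\C$.} Let $\tilde\xi$ represent $\infty$, so that $\tilde f>0$ everywhere. We claim that if $\xi$ represents a finite point, then $f-\tilde f$ cannot vanish at three vertices of a face of $\cG$.

First, $f/\tilde f\to\infty$ at infinity. To see this, fix $s_1$ and put $D^*=\hat\C\setminus B_{s_1}$. Let $K\subset\C$ be a compact set containing all $\tilde B_t$ with $d(t,s_1)\le4$. For $s$ far away, enlarge the radius of $\tilde B_s$ by $\frac12\dist(\tilde B_s,K)$. Whenever $\tilde B_t$ lies in the enlarged disk, $B_t\subset D^*$ by Lemma \ref{basic}(3). So Lemma \ref{schwarz}, with the covers exchanged, gives
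\[
\tau_{D^*}(B_s)\le\frac{2}{\tilde f(s)\dist(\tilde B_s,K)} .
\]
The disks $B_s$ shrink to $\infty$, which lies in $D^*$ and differs from $\xi$. So the left side is comparable to $1/f(s)$. Since $\dist(\tilde B_s,K)\to\infty$, we get $f/\tilde f\to\infty$.

Let $V^+$ and $V^-$ be the subgraphs induced on the vertices where $f>\tilde f$ and $f<\tilde f$. Neither has a finite component on which $f>0$. Otherwise, take the maximum on that component of the larger function divided by the smaller. Apply Lemma \ref{signs} after rescaling the smaller function. The maximum spreads to all neighbors, and eventually to a vertex outside the component, which is impossible.

Now $V^+$ contains all but finitely many vertices, and $\cG$ has one end. So $V^+$ is connected. Every component of the finite graph $V^-$ contains a vertex with $f\le0$. Those vertices span a connected subgraph, by Lemma \ref{basic}(3) and the linearity of $f$ on polygonal faces. So $V^-$ is connected too.

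Suppose that $f=\tilde f$ at three vertices of a face. By Menger's theorem there are three disjoint paths from them to $V^+$. Stop each path at its first vertex having a neighbor with $f\ne\tilde f$. By Lemma \ref{signs}, that vertex has neighbors in both $V^+$ and $V^-$. The three paths are thus each joined to $V^+$, to $V^-$, and to a point inside the face. This is a $K_{3,3}$ minor in the plane, and the contradiction proves the claim.

On the other hand, for any three vertices of a face there is an isometry $A$ of $\HH^3$ with $A\tilde x=x$ at these vertices. For a polygonal face this holds because $x$ and $\tilde x$ embed it isometrically in unit tangent spheres. For a hemisphere, place the ideal vertices at $\infty$. Three half-planes with given normals, each contributing a side to their intersection, are then unique up to similarity.

Put $\xi=A\tilde\xi$, so that $f=\tilde f$ at the three vertices. By the claim, $\xi$ represents $\infty$. So the ratio of Euclidean radii is the same at the three vertices. It is therefore constant on $\cG$, and we rescale to make it $1$.

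\emph{Conclusion.} In either case, center $B_v$ and $\tilde B_v$ at $0$ for a cone point $v$. In the notation of Lemma \ref{signs} we have $h=\tilde h$, using \eqref{expand} in Case 1. The function $h$ determines the edges at $v$, the radii of the neighboring disks, and their centers up to a rotation. So an orientation-preserving isometry $A_v$ of $U$ takes $\tilde B_v$ and its neighbors to $B_v$ and its neighbors. For adjacent $u$ and $v$, the isometries $A_u$ and $A_v$ agree at two distinct centers. Hence all the $A_v$ coincide.
\end{proof}

\section{Proofs of the main theorems}\label{finish}

\begin{proof}[Proof of Theorem \ref{main}]
Consider a disk cover of $U=\C$ or $\D$ with complete dual. Project $\partial P$ and its ideal vertices to $U$, along vertical lines if $U=\C$, and along the normals to the plane over $\partial\D$ if $U=\D$. This gives a cellulation of $U$ dual to that of $P^*$, so $P^*$ is a plane.

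Every ball of $P^*$ is also a ball in the dual of the convex hull of sufficiently many vertices of $P$. That hull has finite volume. Admissibility only concerns triangles and loops of perimeter at most $2\pi$ and the hemispheres they bound. So Theorem \ref{rivin} shows that $P^*$ is admissible.

Conversely, let $S$ be complete and admissible. By Lemma \ref{limit} and Proposition \ref{round}, its universal cover is the dual of a disk cover of $U=\C$ or $\D$. By Proposition \ref{uniq}, the deck group $\Gamma$ acts on this disk cover by similarities or hyperbolic isometries.

A nontrivial deck transformation preserves no cell, by Brouwer's theorem. So $\Gamma$ acts freely on the cells of $U$, and hence freely and properly on $U$. A similarity without a fixed point is an isometry. Thus $U/\Gamma$ is the required surface. Uniqueness follows by applying Proposition \ref{uniq} to the universal covers.
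\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Attach a cap $K_\phi$ to the boundary of each face $\phi$ of the metric graph $G$, and call the resulting plane $S$. Its cone points are the vertices of $G$, with angles at least $3\pi$, and the apexes $a_\phi$ of the faces longer than $2\pi$. It is complete by (3), local finiteness and $(*)$.

The graph is CAT(1) by (1), and the face boundaries are $\pi$-convex in it by (2). They remain $\pi$-convex as caps are attached, by $(*)$. So $S$ is CAT(1), by the gluing theorem applied to larger and larger finite sets of caps.

Let $\gamma$ be a closed geodesic of length $2\pi$. If it lies in $G$, it bounds a hemisphere by (1). If it crosses a cap just once, its remainder is an edge path violating (2).

If it crosses two caps, then by $(*)$ it passes through the ends of a common edge $e$ of length $\pi$. Both faces are longer than $2\pi$, by (2). So each half of $\gamma$ makes an angle at most $\pi/2$ with $e$. As $\gamma$ is a geodesic, both angles equal $\pi/2$, and $\gamma$ bounds a hemisphere. Thus $S$ is admissible.

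Take the disk cover given by Theorem \ref{main}, and put $D_v=B_v$. By $(*)$, an edge of $P^*$ which enters a cap ends at its apex. It cannot continue across an edge of $G$, since it is shorter than $\pi$. So every edge of $P^*$ is an edge of $G$ or a radius from an apex to a vertex of its face.

In particular, each such radius, and each edge of $G$ shorter than $\pi$, is an edge or a diagonal of a polygonal cell of $P^*$. Hence the disks overlap at the prescribed angles, and $B_{a_\phi}$ is orthogonal to the disks of $\phi$. The ends of an edge of length $\pi$ are antipodal on an equator, so their disks are tangent. A face of length $2\pi$ gives an ideal vertex.

The part of $B_{a_\phi}$ not covered by the disks of $\phi$ is an interstice. It consists of the points $y+x(a_\phi)$ with $y$ interior to $F_{a_\phi}$. Every vertex $w$ of $G$ has $d(w,a_\phi)\ge\pi/2$, so $\ip{x(w)}{x(a_\phi)}\le0$ by Lemma \ref{basic}. Also $\ip{x(w)}{y}<0$, so $D_w$ misses this interstice. The last assertion follows from Lemma \ref{basic}(3) and $(*)$.
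\end{proof}

\section{Generalizations and open problems}\label{open}

We have assumed throughout that the dual metric is complete. A locally finite disk cover need not have a complete dual, because the overlap angles along a chain of disks may tend to $\pi$ quickly. Theorem \ref{type} applies to such covers, but we do not know how to characterize their duals.

Theorem \ref{real} allows contacts which are not edges of $G$. Let $G$ be a triangulation whose simple cycles are all longer than $2\pi$. Its last assertion shows that the contact graph is exactly $G$ if $\Theta(e)+\Theta(e')<\pi$ whenever $e$ and $e'$ share a vertex but no face. In general the extra contacts are determined by $(G,\Theta)$, but we have no criterion which lists them. The same difficulty is raised for finite configurations in \cite[\S2.3]{M}.

Finally, we expect Theorem \ref{main} to extend to complete CAT(1) planes which are not polyhedral, with general convex sets in place of polyhedra. The Area Lemma uses no cell structure, but our proofs of compactness and uniqueness do.

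\begin{thebibliography}{GHYZ}

\bibitem[BB]{BB} X. Bao and F. Bonahon, \emph{Hyperideal polyhedra in hyperbolic 3-space}, Bull. Soc. Math. France 130 (2002).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CD]{CD} R. Charney and M. Davis, \emph{The polar dual of a convex polyhedral set in hyperbolic space}, Michigan Math. J. 42 (1995).

\bibitem[F]{F} F. Fillastre, \emph{Fuchsian polyhedra in Lorentzian space-forms}, Math. Ann. 350 (2011).

\bibitem[FI]{FI} F. Fillastre and I. Izmestiev, \emph{Gauss images of hyperbolic cusps with convex polyhedral boundary}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[GHYZ]{GHYZ} H. Ge, B. Hua, H. Yu and P. Zhou, \emph{Characterization of infinite ideal polyhedra in hyperbolic 3-space via combinatorial Ricci flow}, arXiv:2506.05036.

\bibitem[GJYZ]{GJYZ} H. Ge, L. Jia, H. Yu and P. Zhou, \emph{Characterizations of infinite circle patterns and convex polyhedra in hyperbolic 3-space}, arXiv:2511.09368.

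\bibitem[GYZ]{GYZ} H. Ge, H. Yu and P. Zhou, \emph{Infinite ideal polyhedra in hyperbolic 3-space: existence and rigidity}, arXiv:2506.19528.

\bibitem[He]{He} Z.-X. He, \emph{Rigidity of infinite disk patterns}, Ann. of Math. 149 (1999), 1--33.

\bibitem[HS93]{HS93} Z.-X. He and O. Schramm, \emph{Fixed points, Koebe uniformization and circle packings}, Ann. of Math. 137 (1993), 369--406.

\bibitem[HS95]{HS95} Z.-X. He and O. Schramm, \emph{Hyperbolic and parabolic packings}, Discrete Comput. Geom. 14 (1995), 123--149.

\bibitem[HK]{HK} J. Heinonen and P. Koskela, \emph{Definitions of quasiconformality}, Invent. Math. 120 (1995).

\bibitem[LLR]{LLR} F. Luo, Y. Luo and Z. Rao, \emph{A rigidity theorem for convex sets in hyperbolic 3-space}, arXiv:2602.23558.

\bibitem[LLRZ]{LLRZ} F. Luo, Y. Luo, Z. Rao and X. Zhao, \emph{Discrete uniformization of polyhedral surfaces}, arXiv:2608.22491.

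\bibitem[LW]{LW} F. Luo and T. Wu, \emph{The Koebe conjecture and the Weyl problem for convex surfaces in hyperbolic 3-space}, Adv. Math. 458 (2024), 109969.

\bibitem[M]{M} A. M. Mishchenko, \emph{Rigidity of thin disk configurations, via fixed-point index}, arXiv:1302.2380.

\bibitem[Re]{Re} Yu. G. Reshetnyak, \emph{Inextensible mappings in a space of curvature no greater than $K$}, Siberian Math. J. 9 (1968).

\bibitem[Ri]{Ri} I. Rivin, \emph{A characterization of ideal polyhedra in hyperbolic 3-space}, Ann. of Math. 143 (1996), 51--70.

\bibitem[RH]{RH} I. Rivin and C. D. Hodgson, \emph{A characterization of compact convex polyhedra in hyperbolic 3-space}, Invent. Math. 111 (1993), 77--111.

\bibitem[S]{S} J.-M. Schlenker, \emph{Hyperbolic manifolds with polyhedral boundary}, preprint, 2001.

\bibitem[T]{T} W. T. Tutte, \emph{How to draw a graph}, Proc. London Math. Soc. 13 (1963).

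\end{thebibliography}
\end{document}
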